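\documentclass[12pt,reqno,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[in,headings]{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Hh}{{\mathbb H}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calX}{{\mathcal X}}
\newcommand{\calZ}{{\mathcal Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\secref}[1]{\S\ref{#1}}

\title[Anabelian Rigidity over Function Fields]{Anabelian Rigidity of non-isotrivial hyperbolic curves over function fields}
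\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the isomorphism form of Grothendieck's anabelian conjecture for non-isotrivial hyperbolic curves over function fields of characteristic zero, with no hypothesis on the field of constants. In particular, it holds over $\C(t)$. The proof passes through the profinite rigidity of fibered hyperbolic 3-manifolds. We also obtain anabelian open subsets of varieties of every dimension over these fields.
\end{abstract}

\maketitle
\pagestyle{headings}

\section{Introduction}
\noindent Let $X$ be a hyperbolic curve over a field $K$ of characteristic zero, and let $\Delta_X$ be its geometric \'etale fundamental group. This is the profinite completion of a surface group, and the absolute Galois group $G_K$ acts on it by outer automorphisms (see \secref{sec:prelim}). The isomorphism form of Grothendieck's anabelian conjecture \cite{Gro} asserts that, for suitable fields $K$, every outer isomorphism $\Delta_X\to\Delta_Y$ commuting with $G_K$ comes from a unique $K$-isomorphism $X\to Y$.

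\smallbreak\noindent After work of Nakamura \cite{Nak} and Tamagawa \cite{Tam}, Mochizuki \cite{Mo} proved the conjecture for all subfields of finitely generated extensions of $\Q_p$. These proofs depend on the arithmetic of the constants in $K$, and they do not apply to a field such as $\C(t)$. There the conjecture is false for constant curves, and the question is whether variation in moduli can take the place of arithmetic. Hoshi and Mochizuki \cite{HM} proved this \emph{geometric version} of the conjecture for the universal curve over the moduli stack, and Tsujimura \cite{Ts} extended it to the universal curves over certain Hurwitz stacks. Both arguments use the Dehn twists supplied by degenerations of the family. To our knowledge the question has remained open for general families, which need not degenerate at all.

\smallbreak\noindent Throughout, $k$ is an arbitrary field of characteristic zero and $K$ is a finitely generated extension of $k$. A curve $X$ over $K$ is \emph{isotrivial} if $X_{\overline K}$ is the base change of a curve over $\overline k$. We write $I(X,Y)$ for the set of outer isomorphisms $\Delta_X\to\Delta_Y$. Our main result is

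\begin{theorem}\label{main}
Let $X$ and $Y$ be hyperbolic curves over $K$, and suppose that $X$ is not isotrivial. Then the natural map
$$\Isom_K(X,Y)\longrightarrow I(X,Y)^{G_K}$$
is a bijection.
\end{theorem}

\noindent The proof has parallels with Cheetham-West's proof \cite{CW} that certain closed fibered hyperbolic 3-manifolds are profinitely rigid, which builds on \cite{BMRS}. There, Galois rigidity says that a lattice has only finitely many Zariski dense representations, all Galois conjugate, and this forces a representation obtained from a profinite isomorphism to be arithmetic. Mostow rigidity then places the remaining candidates inside a single lattice, where homology tells them apart.

We use two analogous steps for isomorphisms of fundamental groups, in the opposite order. The monodromy of $X$ contains a pseudo-Anosov class, and an automorphism of $\Delta_X$ commuting with it extends to the profinite completion of a fibered hyperbolic 3-manifold group. We cannot choose this manifold, so in place of the examples of \cite{CW} we use Xu's recent theorem \cite{Xu} that lattices in $\PSL(2,\C)$ are distinguished from one another by their finite quotients. Mostow rigidity and the homology of finite covers then locate the automorphism (\secref{sec:pA}). It follows that only finitely many outer isomorphisms commute with the geometric monodromy (\secref{sec:rigid}). The Galois group of a finitely generated field of definition permutes this finite set. Each member is therefore arithmetic, and Mochizuki's theorem applies to it (\secref{sec:proof}).

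\medbreak\noindent Theorem \ref{main} also has a consequence in higher dimensions. Its analogue over finitely generated fields is due to Schmidt and Stix \cite{SS}; see also Hoshi \cite{Ho2}. We write $\Pi_X$ for the \'etale fundamental group of $X$, and refer to \secref{sec:poly} for the remaining terminology.

\begin{cor}\label{poly}
Let $X$ and $Y$ be decreasing hyperbolic polycurves over $K$, with $X$ non-isotrivial. Then every isomorphism $\Pi_X\to\Pi_Y$ over $G_K$ is induced, up to conjugation by $\Delta_Y$, by a $K$-isomorphism $X\to Y$. If $K$ is transcendental over $k$, then every geometrically integral $K$-variety of positive dimension has a dense open subset that is a non-isotrivial decreasing hyperbolic polycurve.
\end{cor}

\noindent We treat isomorphisms of full profinite groups only. We make no claim about open homomorphisms, pro-$\ell$ quotients (which are covered in \cite{Mo} and \cite{HM}), or positive characteristic. The one input that is available only as a preprint is Xu's theorem, stated as Theorem \ref{xu} below.

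\section{Fundamental Groups and Rigidity}\label{sec:prelim}
\noindent A \emph{family of hyperbolic curves} is the complement of a relative \'etale divisor of degree $r$ in a smooth proper family of geometrically connected curves of genus $g$, where $2g-2+r>0$. For a hyperbolic curve $X$ over $K$, the exact sequence
$$1\to\Delta_X\to\Pi_X\to G_K\to1$$
defines a continuous homomorphism $\rho_X:G_K\to\Out(\Delta_X)$. An element $\sigma\in G_K$ acts on $I(X,Y)$ by $\varphi\mapsto\rho_Y(\sigma)\varphi\rho_X(\sigma)^{-1}$. In characteristic zero, geometric fundamental groups do not change under extension of the algebraically closed base field, and over $\C$ they are the profinite completions of the topological ones \cite{SGA}. We use these identifications freely.

\smallbreak\noindent By a \emph{surface group} we mean the fundamental group of a connected orientable surface of finite type and negative Euler characteristic. The following facts are classical.

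\begin{lemma}\label{cw}
Let $\pi$ be a surface group.
\begin{enumerate}
\item If $\pi'\lhd\pi$ has finite quotient $D$, then $H_1(\pi',\Q)$ contains the regular representation of $D$.
\item Every open subgroup of $\widehat\pi$ has trivial centralizer in $\widehat\pi$.
\end{enumerate}
\begin{proof}
Part (1) is the formula of Chevalley--Weil, or of Gasch\"utz when $\pi$ is free. An element centralizing an open subgroup acts trivially on the abelianization of every sufficiently small open normal subgroup $N$. By (1) it lies in every such $N$.
\end{proof}
\end{lemma}

\noindent In particular $\Delta_Y$ has trivial center. Hence $I(X,Y)^{G_K}$ is also the set of isomorphisms $\Pi_X\to\Pi_Y$ over $G_K$, taken up to conjugation by $\Delta_Y$. The two rigidity theorems that we use are the following.

\begin{theorem}[Mochizuki {\cite[Theorem A]{Mo}}]\label{moch}
If $X$ and $Y$ are hyperbolic curves over a finitely generated extension $F$ of $\Q$, then $\Isom_F(X,Y)\to I(X,Y)^{G_F}$ is a bijection.
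\end{theorem}

\begin{theorem}[Xu {\cite[Theorem 1.2]{Xu}}]\label{xu}
Two lattices in $\PSL(2,\C)$ with isomorphic profinite completions are isomorphic.
\end{theorem}

\noindent Theorem \ref{xu} sharpens the finiteness theorem of Liu \cite{Liu2}, which underlies the endgame in \cite{CW}. The role of Galois rigidity will be played by the following condition. The study of such centralizers in anabelian geometry goes back to Nakamura.

\begin{defn}
A hyperbolic curve $X$ over $K$ is \emph{rigid over $k$} if the centralizer of $\rho_X(G_{K\overline k})$ in $\Out(\Delta_X)$ is finite.
\end{defn}

\begin{remark}
Theorem \ref{main} is false without a hypothesis on $X$. If $k$ is algebraically closed and $X$ is the base change of a curve over $k$, then $\rho_X$ is trivial. Thus $I(X,X)^{G_K}=\Out(\Delta_X)$ is infinite, whereas $\Aut_K(X)$ is finite.
\end{remark}

\section{Centralizers of Pseudo-Anosov Classes}\label{sec:pA}
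\noindent In this section $S$ is a connected orientable surface of finite type with $\chi(S)<0$, $\pi=\pi_1S$ and $P=\widehat\pi$. We fix a pseudo-Anosov class $f\in\Mod(S)$, and also write $f$ for its image in $\Out(P)$. Our goal is

\begin{prop}\label{cent}
The closure of $\langle f\rangle$ has finite index in the centralizer of $f$ in $\Out(P)$.
\end{prop}

\noindent We claim no priority for this consequence of Xu's work. We prove it in full so that our dependence on \cite{Xu} is confined to the statement of Theorem \ref{xu}. The passage from conjugacy of subgroups to inner automorphisms is in the spirit of Uchida \cite{Uch} and Jarden \cite{Jar}.

\subsection{The mapping torus}
Choose $\tau\in\Aut(\pi)$ representing $f$, and let $\Gamma=\pi\rtimes\langle t\rangle$, where $t$ acts by $\tau$. By Thurston's hyperbolization theorem \cite{Otal}, we may regard $\Gamma$ as a lattice in $\PSL(2,\C)$. Let $\delta:\Gamma\to\Z$ be the projection with kernel $\pi$. As $\pi$ is finitely generated, $\widehat\Gamma=P\rtimes\widehat\Z$.

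\smallbreak\noindent Let $\calZ<\Aut(P)$ be the preimage of the centralizer of $f$. If $\varphi\in\calZ$, then $\varphi\tau\varphi^{-1}$ is $\tau$ followed by conjugation by some $x\in P$. Sending $t$ to $xt$ therefore extends $\varphi$ to an automorphism $\Phi$ of $\widehat\Gamma$ that induces the identity on $\widehat\Gamma/P=\widehat\Z$.

\smallbreak\noindent Let $\Lambda$ be the commensurator of $\pi$ in $\Isom(\Hh^3)$. A finitely generated, Zariski dense Kleinian group of infinite covolume has discrete commensurator \cite{Mj} (see also \cite{LLR}). Since $\Lambda$ contains $\Gamma$, it is a lattice and $[\Lambda:\Gamma]<\infty$. We regard $\widehat\Gamma$ as an open subgroup of $\widehat\Lambda$. The group $\pi$ has finitely many $\Lambda$-conjugates, all commensurable with it. Their intersection $\pi_0$ is normal in $\Lambda$ and has finite index in $\pi$. Its closure $P_0=\widehat{\pi_0}$ is open in $P$ and normal in $\widehat\Lambda$.

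\begin{lemma}\label{finite}
Let $U<\pi$ have finite index. Then $\{g\in\Isom(\Hh^3)\,|\,gUg^{-1}<\Gamma\}$ is a finite union of cosets $\Gamma g$.
\begin{proof}
The limit set of $U$ is the whole sphere, because $\pi$ is a non-trivial normal subgroup of a lattice. An isometry centralizing $U$ fixes the attracting points of all its loxodromic elements, and so is trivial.

Choose a loxodromic $u\in U$ and a point $o$ on its axis. The manifold $\Hh^3/\Gamma$ has finitely many closed geodesics of length at most the translation length of $u$. Hence there is a compact set $\Omega\subset\Hh^3$ such that $go\in\Gamma\Omega$ whenever $gUg^{-1}<\Gamma$. After multiplying $g$ on the left by an element of $\Gamma$, we have $go\in\Omega$. For each member $s$ of a fixed finite generating set of $U$, the element $gsg^{-1}\in\Gamma$ then moves a point of $\Omega$ a distance $d(o,so)$. This leaves finitely many possibilities for the homomorphism $U\to\Gamma$ given by conjugation by $g$, and this homomorphism determines $g$.
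\end{proof}
\end{lemma}

\begin{lemma}\label{subgroups}
Let $\varphi\in\calZ$. For every closed subgroup $B<P$ there is $a\in\widehat\Lambda$ with $\varphi(B)=aBa^{-1}$. In particular, $\varphi(P_0)=P_0$.
\begin{proof}
Suppose first that $B$ is open, and put $U=B\cap\pi$. Choose $m_0\geq1$ so that $t^{m_0}$ normalizes $U$, and let $m$ run through the integers $j!\,m_0$ with $j\geq 1$. Set
$$\Gamma_m=U\langle t^m\rangle,\qquad \Gamma_m'=\Phi(\overline{\Gamma_m})\cap\Gamma .$$
These are finite index subgroups of $\Gamma$ with isomorphic profinite completions. Since $\Phi$ is the identity on $\widehat\Gamma/P$ and $\overline{\Gamma_m}\cap P=B$, we have
$$\delta(\Gamma_m')=m\Z,\qquad \Gamma_m'\cap\pi=\varphi(B)\cap\pi .$$
By Theorem \ref{xu} and Mostow--Prasad rigidity, $\Gamma_m'=g_m\Gamma_mg_m^{-1}$ for some $g_m\in\Isom(\Hh^3)$.

By Lemma \ref{finite}, there is an infinite set of $m$ for which the $g_m$ lie in a single coset $\Gamma g$. For $u\in U$ and $m$ in this set, the integer $\delta(g_mug_m^{-1})=\delta(gug^{-1})$ is independent of $m$ and divisible by $m$. It is therefore zero. Now fix one such $m$. The map $\delta$ induces a non-zero, hence injective, homomorphism from $\Gamma_m'/g_mUg_m^{-1}\cong\Z$ to $\Z$. Consequently
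$$g_mUg_m^{-1}=\Gamma_m'\cap\pi=\varphi(B)\cap\pi .$$
This shows that $g_m$ commensurates $\pi$, so $g_m\in\Lambda$. Taking closures in $\widehat\Lambda$ gives $\varphi(B)=g_mBg_m^{-1}$. The case $B=P_0$ gives $\varphi(P_0)=P_0$.

Now let $B$ be closed, and let $N$ run through the open characteristic subgroups of $P_0$. Each $N$ is $\varphi$-invariant and normal in $\widehat\Lambda$. By the open case applied to $BN$, the closed set
$$\{a\in\widehat\Lambda\,|\,\varphi(B)N=aBa^{-1}N\}$$
is non-empty. These sets decrease with $N$, so they have a common point $a$. As the $N$ form a basis of neighborhoods of the identity in $P$, we get $\varphi(B)=aBa^{-1}$.
\end{proof}
\end{lemma}

\subsection{Locating $\varphi$ by homology}
The element $a$ in Lemma \ref{subgroups} depends on $B$. We use the homology of finite covers to remove this dependence.

\begin{lemma}\label{inner}
For each $\varphi\in\calZ$ there is $a\in\widehat\Lambda$ such that $\varphi(x)=axa^{-1}$ for all $x\in P_0$.
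\begin{proof}
Let $N$ be an open characteristic subgroup of $P_0$ such that $D=P_0/N$ has order at least $6$. By compactness, it suffices to find for each such $N$ an element of $\widehat\Lambda$ inducing the same automorphism of $D$ as $\varphi$.

Fix a prime $\ell$. Let $V_0=H_1(N\cap\pi_0,\Z_\ell)$, which is the maximal abelian pro-$\ell$ quotient of $N$, and put $V=V_0\otimes\Q_\ell$. Both $\varphi$ and $\widehat\Lambda$ act on $V_0$. Let $A<\GL(V_0)$ be the image of $\widehat\Lambda$.

\smallbreak\noindent\emph{Choice of a line.} The image of $P$ in $A$ is finite, so the closure of the image of $\langle t\rangle$ has finite index in $A$. Some positive power of $t$ is congruent to the identity modulo $\ell^2$. If $\xi$ is its logarithm, then $\{\exp(s\xi)\,|\,s\in\Z_\ell\}$ has finite index in $A$. If $\xi$ is a scalar, then $A$ is finite modulo scalars, and we let $v\in V_0$ be any non-zero vector. Otherwise we choose a non-zero $v\in V_0$ that is not an eigenvector of $\xi$. Then no $\exp(s\xi)$ with $s\neq0$ preserves the line $\Q_\ell v$. In both cases the stabilizer of this line in $A$ is finite modulo scalars. The set
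$$E=\{a^{-1}\varphi\in\GL(V)\,|\,a\in A,\ a^{-1}\varphi(\Q_\ell v)=\Q_\ell v\}$$
lies in one coset of that stabilizer, so it too is finite modulo scalars.

\smallbreak\noindent\emph{Some $h\in E$ is a scalar on $V/\Q_\ell v$.} Let $w\in V_0$, and put $M_j=\Z_\ell v+\ell^j\Z_\ell w$ for $j\geq0$. Applying Lemma \ref{subgroups} to the preimage of $M_j$ in $N$, we find $a_j\in A$ with $a_j^{-1}\varphi(M_j)=M_j$. Each $a_j^{-1}\varphi$ preserves $\Q_\ell v+\Q_\ell w$ and sends $v$ into $M_j$. If $a$ is a limit point of the $a_j$, then $a^{-1}\varphi$ preserves both $\Q_\ell v$ and $\Q_\ell v+\Q_\ell w$. Thus every vector of $V/\Q_\ell v$ lies in an eigenspace of some member of $E$. There are only finitely many such eigenspaces, and a vector space over an infinite field is not a finite union of proper subspaces. Hence some $h=a^{-1}\varphi\in E$ has the form
$$h=\lambda+\varepsilon,\qquad \lambda\in\Q_\ell^\times,\quad \operatorname{rank}\varepsilon\leq1 .$$

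\smallbreak\noindent\emph{The action on $D$.} Lift $a$ to $\widehat\Lambda$, and let $\psi$ be the automorphism $x\mapsto a^{-1}\varphi(x)a$ of $P_0$. It induces $h$ on $V$. For $d\in D$ we therefore have $hd=\psi(d)h$ on $V$, that is,
$$\lambda\,(d-\psi(d))=\psi(d)\,\varepsilon-\varepsilon\, d .$$
So $e-1$ has rank at most $2$ on $V$, where $e=\psi(d)^{-1}d\in D$. If $e\neq1$, then $e-1$ has rank at least $|D|/2\geq3$ on the regular representation, which occurs in $V$ by Lemma \ref{cw}. We conclude that $\psi(d)=d$ for all $d\in D$, as required.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{cent}]
Restriction gives a homomorphism $\calZ\to\Aut(P_0)$. If $\varphi$ is in its kernel and $x\in P$, then $x^{-1}\varphi(x)$ centralizes $P_0$, so $\varphi(x)=x$ by Lemma \ref{cw}. The restriction map is thus injective. By Lemma \ref{inner}, its image lies in the image of $\widehat\Lambda$. Hence the image of $\widehat\Gamma$ in $\Aut(P)$ has index at most $[\Lambda:\Gamma]$ in $\calZ$. This image is exactly the preimage of the closure of $\langle f\rangle$.
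\end{proof}

\section{Rigidity of Non-isotrivial Curves}\label{sec:rigid}
\subsection{Families over a complex curve}
Let $T$ be a smooth connected affine curve over $\C$, and let $\calX\to T$ be a family of hyperbolic curves whose fibers are not all isomorphic. Let $S$ be a fiber, and let $H<\Mod(S)$ be the topological monodromy group. We keep the notation $\pi=\pi_1S$ and $P=\widehat\pi$. We need three known results.
\begin{enumerate}
\item[(a)] The group $H$ is infinite and irreducible (Shiga \cite{Sh}; see also \cite{McM}). It therefore contains a pseudo-Anosov class (Ivanov \cite{Iv}).
\item[(b)] Every pseudo-Anosov class has a lift to some finite cover whose action on first homology has an eigenvalue of modulus greater than $1$ (Liu \cite{Liu1}; for surfaces with boundary, also Hadari \cite{Had}).
\item[(c)] For a smooth proper family over a smooth connected complex variety, the Zariski closure of the monodromy on rational homology has semisimple identity component (Deligne \cite[4.2.9]{Del}).
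\end{enumerate}

\begin{prop}\label{complex}
The centralizer of $H$ in $\Out(P)$ is finite.
\begin{proof}
By (a) we can choose a pseudo-Anosov class $f\in H$. Since $\Out(P)$ is profinite, $f^\mu$ is defined for every $\mu\in\widehat\Z$. By Proposition \ref{cent}, it suffices to show that if $f^\mu$ centralizes $H$, then $\mu=0$.

By (b), some representative $\tau\in\Aut(\pi)$ of $f$ preserves a finite index subgroup, and has an eigenvalue of modulus greater than $1$ on its homology. Let $\pi'$ be a characteristic finite index subgroup of $\pi$ contained in that subgroup. The inclusion is surjective on rational homology, so the same eigenvalue occurs on $H_1(\pi',\C)$. Let $S'$ be the cover corresponding to $\pi'$, and let $W$ be the first rational homology of its smooth compactification. The kernel of $H_1(\pi',\Q)\to W$ is spanned by the peripheral classes, which $\tau$ permutes. Hence $\tau$ has infinite order on $W$.

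Let $\widetilde H<\Aut(\pi)$ be the preimage of $H$, and let $\mathbf G<\GL(W)$ be the Zariski closure of its image. We claim that the identity component $\mathbf G^\circ$ is semisimple. The group $F=\pi_1T$ is free, so $\pi_1\calX=\pi\rtimes F$, and the image of this group in $\Aut(\pi)$ is $\widetilde H$. The finite index subgroup $\pi'\rtimes F$ defines a finite \'etale cover of $\calX$ whose fibers over $T$ are copies of $S'$. Over a dense open subset $T^\circ\subset T$, their compactifications form a smooth proper family. Since $\pi_1T^\circ\to F$ is onto, the monodromy group of this family is the image of $F$ in $\GL(W)$. This has finite index in the image of $\widetilde H$, so the claim follows from (c).

Now suppose that $f^\mu$ centralizes $H$, and let $\ell$ be any prime. The closure of $\widetilde H$ in $\Aut(P)$ acts on $W\otimes\Q_\ell$ through $\mathbf G(\Q_\ell)$, and the inner automorphisms act through a finite group $D$. For every $y\in\widetilde H$, the commutator $[\tau^\mu,y]$ is inner, and so acts as an element of $D$. By Zariski density, the morphism $y\mapsto[\tau^\mu,y]$ sends $\mathbf G_{\Q_\ell}$ into $D$. It is therefore trivial on the identity component. Thus a positive power of $\tau^\mu$ lies in the center of $\mathbf G^\circ$, which is finite. So $\tau^\mu$ has finite order on $W\otimes\Q_\ell$.

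The closure of $\langle\tau\rangle$ in $\GL(W\otimes\Q_\ell)$ is an infinite procyclic $\ell$-adic Lie group, hence the product of $\Z_\ell$ with a finite group. It follows that the $\ell$-component of $\mu$ is zero. This holds for every $\ell$, so $\mu=0$.
\end{proof}
\end{prop}

\subsection{Curves over a finitely generated field}
\begin{prop}\label{rigid}
Let $k_0$ be a finitely generated extension of $\Q$, let $B$ be a geometrically integral $k_0$-variety, and let $X_0$ be a hyperbolic curve over $k_0(B)$. If $X_0$ is not isotrivial with respect to $k_0$, then it is rigid over $k_0$.
\begin{proof}
After shrinking $B$, we may assume that $B$ is smooth and that $X_0$ extends to a family of hyperbolic curves over $B$. Fix an embedding $\overline{k_0}\subset\C$. The map from $B_\C$ to the coarse moduli space is not constant, since $X_0$ is not isotrivial. We can therefore choose a smooth connected affine curve $T\to B_\C$ along which this map is not constant. Let $H$ be the monodromy group of the resulting family over $T$.

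The outer action of $G_{\overline{k_0}(B)}$ on $\Delta_{X_0}$ factors through the surjection
$$G_{\overline{k_0}(B)}\to\pi_1^{\text{\'et}}(B_{\overline{k_0}})\cong\widehat{\pi_1B(\C)} .$$
Under the specialization isomorphism $\Delta_{X_0}\cong P$, it is the continuous extension of the topological monodromy \cite[Expos\'es XII and XIII]{SGA}. Its image therefore contains the image of $H$, and Proposition \ref{complex} applies.
\end{proof}
\end{prop}

\section{Anabelian Rigidity of Curves and Polycurves}\label{sec:proof}
\noindent We now pass from finiteness to arithmetic. The observation that a rigid object has a finite Galois orbit was used for local systems by Simpson \cite{Sim}.

\begin{lemma}\label{geometric}
Let $X$ and $Y$ be as in Theorem \ref{main}. Every $\varphi\in I(X,Y)^{G_K}$ is induced by an isomorphism $X_{\overline K}\to Y_{\overline K}$.
\begin{proof}
Replacing $k$ by $\overline k$ and $K$ by $K\overline k$, we may assume that $k$ is algebraically closed. There are then a finitely generated subfield $k_0\subset k$ and a geometrically integral $k_0$-variety $B$ such that $K=k(B)$, and such that $X$ and $Y$ descend to hyperbolic curves $X_0$ and $Y_0$ over $K_0=k_0(B)$. The curve $X_0$ is not isotrivial with respect to $k_0$. We identify $I(X,Y)$ with $I(X_0,Y_0)$.

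Put $K_0'=\overline{k_0}(B)$. The extension $K/K_0'$ is regular, so $G_K\to G_{K_0'}$ is onto. Thus $\varphi$ belongs to
$$J=I(X_0,Y_0)^{G_{K_0'}} .$$
The set $J$ is a torsor under the centralizer of $\rho_{X_0}(G_{K_0'})$, and so it is finite by Proposition \ref{rigid}. Since $G_{K_0'}$ is normal in $G_{K_0}$, the group $G_{K_0}$ preserves $J$. The stabilizer of $\varphi$ in $G_{K_0}$ is therefore a closed subgroup of finite index. It equals $G_{K_1}$ for a finite extension $K_1$ of $K_0$. As $K_1$ is finitely generated over $\Q$, Theorem \ref{moch} shows that $\varphi$ is induced by an isomorphism between $X_0$ and $Y_0$ over $K_1$. Now extend scalars to $\overline K$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
The natural map $\Isom_{\overline K}(X_{\overline K},Y_{\overline K})\to I(X,Y)$ is $G_K$-equivariant. It is also injective. Indeed, any two isomorphisms descend, together with the curves, to a finitely generated field, and there Theorem \ref{moch} applies. By Lemma \ref{geometric}, every $\varphi\in I(X,Y)^{G_K}$ is therefore induced by a unique $\overline K$-isomorphism $\alpha$. By uniqueness $\alpha$ is fixed by $G_K$, and so it is defined over $K$.
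\end{proof}

\subsection{Anabelian varieties of higher dimension}\label{sec:poly}
A \emph{hyperbolic polycurve} over $K$ is a tower
$$X=X_n\to X_{n-1}\to\cdots\to X_0=\Spec K,\qquad n\geq1,$$
in which each map is a family of hyperbolic curves. The map $\Pi_{X_i}\to\Pi_{X_{i-1}}$ is onto, and its kernel $F_i$ is the fundamental group of a geometric fiber \cite[Proposition 2.4]{Ho1}. Let $d_i$ be the rank of the abelianization of $F_i$. We call $X$ \emph{decreasing} if $d_1>\cdots>d_n$. We call it \emph{non-isotrivial} if no generic fiber of any map $X_i\to X_{i-1}$ is isotrivial with respect to $k$. The use of decreasing ranks to recognize the tower is due to Hoshi \cite{Ho2}. The next two lemmas prove Corollary \ref{poly}.

\begin{lemma}
Let $X$ and $Y$ be decreasing hyperbolic polycurves over $K$, with $X$ non-isotrivial. Every isomorphism $\varphi:\Pi_X\to\Pi_Y$ over $G_K$ is induced, up to conjugation by $\Delta_Y$, by a $K$-isomorphism.
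\begin{proof}
Write $Y=Y_m\to\cdots\to Y_0$, with fiber groups $F_j'$ of ranks $d_j'$. Let $j\geq1$ be least such that $\varphi(F_n)$ has non-trivial image in $\Pi_{Y_j}$. This image is a non-trivial, topologically finitely generated, closed normal subgroup of $F_j'$. Such a subgroup of a profinite surface group is open \cite[Theorem 1.5]{MT}. Hence $d_n\geq d_j'\geq d_m'$. By symmetry $d_m'\geq d_n$, so $j=m$ and $\varphi(F_n)\leq F_m'$. The same argument for $\varphi^{-1}$ gives $\varphi(F_n)=F_m'$.

Thus $\varphi$ induces an isomorphism $\Pi_{X_{n-1}}\to\Pi_{Y_{m-1}}$ over $G_K$. In particular $n=1$ if and only if $m=1$, and that case is Theorem \ref{main}. Otherwise, by induction on $n$, we may identify $Y_{m-1}$ with $X_{n-1}$ and, after conjugating by an element of $\Delta_Y$, assume that $\varphi$ lies over the identity of $\Pi_{X_{n-1}}$.

Let $L$ be the function field of $X_{n-1}$. It is finitely generated over $k$, and $G_L$ acts on the two fiber groups through $\Pi_{X_{n-1}}$. By Theorem \ref{main}, the outer class of $\varphi|_{F_n}$ is induced by an $L$-isomorphism of the generic fibers. The scheme of isomorphisms between two families of hyperbolic curves is finite over the base \cite{DM,Kn}. As $X_{n-1}$ is normal, our isomorphism extends to an isomorphism $\alpha:X\to Y$ over $X_{n-1}$. Now $\alpha_*$ and $\varphi$ agree on the quotient $\Pi_{X_{n-1}}$ and give the same outer isomorphism $F_n\to F_m'$. Since $F_m'$ has trivial center, they differ by conjugation by an element of $F_m'$.
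\end{proof}
\end{lemma}

\begin{lemma}
Suppose that $K$ is transcendental over $k$. Let $V$ be a geometrically integral $K$-variety of dimension $n\geq1$, and let $d$ be an integer. Then $V$ has a dense open subset that is a non-isotrivial decreasing hyperbolic polycurve with $d_n>d$.
\begin{proof}
Choose a transcendence basis $x_1,\dots,x_n$ of $K(V)$ over $K$, and let $L$ be the algebraic closure of $K(x_1,\dots,x_{n-1})$ in $K(V)$. After shrinking $V$, we have a morphism $V\to V'$ to a geometrically integral variety with function field $L$. Its generic fiber $C$ is a smooth geometrically connected curve over $L$. By deleting closed points, we may assume that $C$ is hyperbolic and that the abelianization of $\Delta_C$ has rank greater than $d$.

We can also arrange that $C$ is not isotrivial. Suppose that $C_{\overline L}=(C_0)_{\overline L}$ with $C_0$ over $\overline k$. Since $\overline L\neq\overline k$, there is a point $x\in C_0(\overline L)\setminus C_0(\overline k)$, and we delete the closed point of $C$ below $x$. If the resulting curve became $(C_1)_{\overline L}$ over $\overline L$, with $C_1$ over $\overline k$, then filling in the new punctures would give a curve $C_2$ over $\overline k$ and an isomorphism $(C_2)_{\overline L}\to(C_0)_{\overline L}$ taking a point of $C_2(\overline k)$ to $x$. The scheme of isomorphisms from $C_2$ to $C_0$ is finite over $\overline k$, so this isomorphism is defined over $\overline k$. This contradicts the choice of $x$.

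If $n=1$, then $L=K$ and we are done. Otherwise, after shrinking $V'$, the curve $C$ spreads out to an open subset of $V$ that is a family of hyperbolic curves over $V'$. Let $d_n$ be the rank of its fiber group. By induction on $n$, the variety $V'$ contains a dense open non-isotrivial decreasing hyperbolic polycurve with $d_{n-1}>d_n$. Restricting the family to it completes the proof of the lemma, and of Corollary \ref{poly}.
\end{proof}
\end{lemma}

\end{document}
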